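\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\def\cal{\mathcal}
\def\op{\operatorname}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title[Unirational quartic fourfolds]{On the density of unirational quartic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth complex hypersurfaces
\begin{equation*}
F(x_0,x_1,x_2,x_3,x_4,x_5)=0,\quad\mbox{where}\quad \deg F=4.
\end{equation*}
We prove that the unirational ones are dense in the space of all quartics, in the
Euclidean topology and hence in the Zariski topology. We also prove that a general
quartic having a plane section with a triple line is unirational. These quartics form a
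family of codimension one.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

A classical construction shows that every smooth complex cubic hypersurface of dimension
at least two is unirational, that is, dominated by a projective space. Morin \cite{Mor}
proved the same for a general quartic in $\PP^n$ with $n\geq 6$ (see also \cite{CM}), and
Segre \cite{Seg} found a smooth unirational quartic in $\PP^4$. For general quartics in
$\PP^4$ and $\PP^5$ the question has remained open; a recent account is given by Massarenti
\cite{Mas}. A smooth quartic fourfold containing a plane is unirational
\cite[Theorem 1.1]{Mas}. These fourfolds form a family of codimension six in the space
$\PP^{125}$ of all quartics, and we know of no larger family in the literature. In
particular, it was not known whether the smooth unirational quartic fourfolds all lie in a
proper closed subvariety of $\PP^{125}$.

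Our purpose is to show that they do not. We prove that {\it smooth unirational quartic
fourfolds are dense in $\PP^{125}$ in the Euclidean topology} (Theorem \ref{main}), and
that they include a family of codimension one (Theorem \ref{divisor}). We do not prove that
the general quartic fourfold is unirational.

Following Segre, we use lines having triple contact with the quartic. Along a rational
surface in the quartic these lines form a bundle of quadric surfaces, and it is enough to
find a rational section. The idea of obtaining such sections on a dense set of parameters
from Noether--Lefschetz loci is due to Voisin \cite{Voi} and to Hassett, Pirutka and
Tschinkel \cite{HPT}; see also Paulsen \cite{Pau}. The use of the Ax--Schanuel theorem to
produce such loci is due to Eterovi\'c and Scanlon \cite{ES} and to Khelifa and Urbanik
\cite{KU}. To apply these ideas we need a rational surface which exists on a general
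quartic, and for which the bundle has at least as many moduli as the number of conditions
imposed by a section. A quartic surface with a triple point just suffices: both numbers
are equal to $70$.

Section \ref{sec2} contains the version of Segre's criterion that we need. In Section
\ref{sec3} we construct the quadric bundle and its discriminant double cover. In Section
\ref{sec4} we bound the rank of the period map of this cover and determine its monodromy,
and in Section \ref{sec5} we deduce the density theorem. Section \ref{sec6} treats the
family of codimension one by a direct construction, which uses only Section \ref{sec2}.
We work over $\C$ throughout.

\section{The equations $\partial_rF=\partial_r^2F=0$}\label{sec2}

Let $X:\;F=0$ be a smooth quartic in $\PP^5$. Given $p\in X$, choose coordinates with
$p=(1:0:\cdots:0)$ and write
\begin{equation}\label{taylor}
F=x_0^3F_1+x_0^2F_2+x_0F_3+F_4,
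\end{equation}
where $F_i$ is a form of degree $i$ in $x_1,\ldots,x_5$. A line is {\it asymptotic} at $p$
if $F$ vanishes on it to order at least three at $p$. These lines are parametrized by
\begin{equation*}
Q_p:\;F_1=F_2=0
\end{equation*}
in $\PP^4$. A point $r\neq p$ lies on one of them exactly when
$\partial_rF(p)=\partial_r^2F(p)=0$, where $\partial_r$ is the derivative in the direction
of $r$. If $m\in Q_p$ is not contained in $X$, its fourth point of intersection with $X$ is
\begin{equation}\label{rho}
\rho(p,m)=(-F_4(m):F_3(m)\,m).
\end{equation}
The restriction of $F_2$ to $F_1=0$ represents the differential of the Gauss map, and this
map is finite. Hence $Q_p$ is a smooth quadric surface for general $p$, and there are only
finitely many points at which $F_1$ divides $F_2$. We call these points {\it flat}.

Through every point of $X$ passes a line of $X$, because $F_1,\ldots,F_4$ have a common
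zero. The normal bundle of a line has degree zero, so the line is free exactly when this
bundle is trivial. The free lines form a family of dimension three. The lines through a
general point are free and finite in number, and the free lines meeting a given subset of
codimension two form a family of dimension at most two; see \cite[II.3.7, II.3.11]{Kol}.

\begin{lem}\label{segre}
Let $Z\subset X$ be a rational surface. Suppose that, at the generic point $p$ of $Z$, the
quadric $Q_p$ is a smooth surface with a point over $\C(Z)$. Then $X$ is unirational.
\end{lem}
\begin{proof}
Put $\Theta=\{(p,m):\;p\in Z,\;m\in Q_p\}$. Exactly one component $\Theta_0$ of $\Theta$
dominates $Z$, and it is a rational fourfold. Any other component has dimension at most
three, since there are only finitely many flat points.

Let $r\in X$ be general. Then $r\notin Z$, and no line of $X$ through $r$ meets $Z$. The
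forms $\partial_rF$ and $\partial_r^2F$ have a common zero $p$ on the projective surface
$Z$. The line $m$ joining $p$ and $r$ is asymptotic at $p$ and is not contained in $X$, so
that $r=\rho(p,m)$. Thus $\Theta$ dominates $X$, and for reasons of dimension so does
$\Theta_0$.
\end{proof}

\section{The equation $x_0f_3+f_4=0$}\label{sec3}

We now take coordinates $x_0,\ldots,x_3,y_1,y_2$ on $\PP^5$, and consider the vector space
$\cal{W}$ of quartics
\begin{equation}\label{normal}
F=f+y_1g_1+y_2g_2+\frac12\sum_{j,k=1}^2h_{jk}y_jy_k+F',\quad\mbox{where}\quad f=x_0f_3+f_4.
\end{equation}
Here $f_3,f_4$ are forms of degrees $3,4$ in $x_1,x_2,x_3$, the $g_j$ are cubic and the
$h_{jk}=h_{kj}$ are quadratic forms in $x_0,\ldots,x_3$, and $F'\in(y_1,y_2)^3$. The section
by $y_1=y_2=0$ is the surface $S_0:\;f=0$, with a triple point at $o=(1:0:0:0)$. The triple
$b=(f,g,h)$ ranges over an affine space of dimension $25+40+30=95$.

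\begin{lem}\label{general}
A general quartic in six variables can be put in the form {\rm(\ref{normal})} by a linear
change of variables.
\end{lem}
\begin{proof}
It is enough to find $F\in\cal{W}$ such that the products of its partial derivatives with
linear forms span all quartics modulo $\cal{W}$, for then the map
$\op{GL}_6\times\cal{W}\to\C^{126}$ is a submersion at $(1,F)$. Setting $x_0=1$ and
$y_1=y_2=0$ identifies $\C^{126}/\cal{W}$ with $\C[x_1,x_2,x_3]/(x_1,x_2,x_3)^3$. Take
\begin{equation*}
f_3=x_1^3+x_2^3+x_3^3,\quad g_1=x_0^3,\quad g_2=x_0^2x_1+x_0x_2x_3.
\end{equation*}
The derivatives of $f$ give $x_1^2,x_2^2,x_3^2$, the multiples of $g_1$ give
$1,x_1,x_2,x_3$, and the multiples of $g_2$ give $x_1+x_2x_3,\;x_1x_2,\;x_1x_3$.
\end{proof}

Suppose that the plane cubic $f_3=0$ is smooth and meets $f_4=0$ in twelve distinct points.
Let $S$ be the blow-up of $\PP^2$ at these points, $E$ the strict transform of the cubic,
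and $\ell$ the pull-back of a line. The map $(-f_4:x_1f_3:x_2f_3:x_3f_3)$ is a resolution
$S\to S_0$ of the normal surface $S_0$. It contracts $E$ to $o$ and is an isomorphism
elsewhere. The pull-back of a plane section is $H=\ell+E$, and
\begin{equation*}
K_S=-E,\quad H^2=4,\quad H\cdot E=0,\quad E^2=-3.
\end{equation*}
Since $S$ embeds in $\PP^3\times\PP^2$, the class $iH+j\ell$ is very ample for $i,j\geq1$.
The sections of $2H$ are the quadratic forms in $x_0,\ldots,x_3$.

Let $e$ be the section of $\OO(E)$ with divisor $E$. On $S$ it divides $x_1,x_2,x_3$, and
therefore every entry of the Hessian matrix $\op{Hess}f$. Put
\begin{equation*}
A=\begin{pmatrix} e^{-1}\op{Hess}f & G\\ G^{t} & eh\end{pmatrix},\quad\mbox{where}\quad
G=\left(\frac{\partial g_j}{\partial x_i}\right),\quad h=(h_{jk}).
\end{equation*}
This is a symmetric form on $\cal{E}=\OO^4\oplus\OO(-E)^2$ with values in $\OO(2H-E)$. We
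write vectors of $\cal{E}$ as $(\xi,\eta)=(\xi_0,\ldots,\xi_3,\eta_1,\eta_2)$. The Hessian
form of $F$ evaluated at $(\xi,e\eta)$ is $e$ times the form $A$ evaluated at $(\xi,\eta)$,
so the two forms are equivalent away from $E$. The determinant of $A$ is a section of $2L$,
where $L=6H-E=5H+\ell$. Let $\Delta$ be its zero scheme.

\begin{lem}\label{open}
The following hold for all $b$ in a non-empty Zariski open set $\cal{B}\subset\C^{95}$.
\begin{enumerate}
\item[(i)] The forms $f_3,f_4$ are as above, and $g_1(o)\neq0$.
\item[(ii)] The cofactor of the entry $eh_{11}$ in $A$ is not identically zero.
\item[(iii)] At no point of $S$ does the kernel of $A$ contain a vector $(\xi,0)\neq 0$.
\item[(iv)] $\Delta$ is a smooth irreducible curve, transversal to $E$.
\end{enumerate}
\end{lem}
\begin{proof}
Condition (i) is clear. Let $x\in\PP^3\setminus\{o\}$; after a change of coordinates fixing
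$o$ we may suppose that $x=(0:1:0:0)$. The Hessian of $F$ at $x$ maps the triples $b$ with
$f(x)=0$ linearly onto the space of symmetric $6\times6$ matrices $(a_{ij})$ with
$a_{00}=a_{11}=0$. This gives (ii).

In this space of matrices, having $(\xi,0)$ in the kernel imposes six conditions if
$(\xi_2,\xi_3)\neq0$, and five conditions for the other $\xi\neq0$. So the matrices with
some such kernel vector have codimension at least $\min(6-3,5-1)=3$. If a matrix of corank
at least two has no such vector, then its kernel is that of its first four rows, and
projects isomorphically onto the $\eta$-plane. The block $h$ is then determined by the
other entries, so these matrices also have codimension at least three. The pairs $(x,b)$
with $x\neq o$ and $f(x)=0$ form a smooth variety of dimension $97$. Hence for general $b$
neither kind of matrix occurs on $S\setminus E$.

At any other pair with $\det A=0$, the derivative of $\det A$ in a direction $\dot h$ is a
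non-zero multiple of $\eta^t\dot h\eta$, where $(\xi,\eta)$ spans the kernel and $\eta\neq0$.
The hypersurface $\det A=0$ in the variety of pairs is therefore smooth there. By generic
smoothness, $\Delta\setminus E$ is a smooth curve for general $b$.

Along $E$ it suffices to give one example. Take $f_3=x_1^3+x_2^3+x_3^3$, $g_1=x_0^3$ and
$g_2=x_0^2(c_1x_1+c_2x_2+c_3x_3)$, with general $c_i\in\C$. At the point $(u_1:u_2:u_3)$ of
the cubic $E$ the form $A$ is
\begin{equation*}
6\sum_{i=1}^3u_i\xi_i^2+6\xi_0\eta_1+2\eta_2\sum_{i=1}^3c_i\xi_i.
\end{equation*}
At most one $u_i$ vanishes, and (iii) follows on $E$. The determinant is a constant multiple
of $c_1^2u_2u_3+c_2^2u_1u_3+c_3^2u_1u_2$. This linear system has no base point on $E$, so
$\det A$ has simple zeros on $E$. Finally, $\Delta$ is connected because $L$ is ample.
\end{proof}

For $b\in\cal{B}$ the matrix $A$ has corank one along the smooth curve $\Delta$. Let
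\begin{equation*}
Y=Y_b:\;w^2=\det A
\end{equation*}
be the double cover of $S$ branched along $\Delta$, with projection $\pi$. These surfaces
form a smooth projective family over $\cal{B}$. They are simply connected, since $S$ is
simply connected and $\Delta$ is smooth and ample \cite{Cor}. We have $K_Y=\pi^*M$, where
$M=K_S+L=6H-2E$ is very ample, and $H^{2,0}(Y)=H^0(S,M)$. Kodaira vanishing and the
Riemann--Roch theorem give
\begin{equation}\label{pg}
h^{2,0}(Y)=1+\tfrac12(6H-E)\cdot(6H-2E)=70.
\end{equation}

\begin{lem}\label{brauer}
Over any small ball $U\subset\cal{B}$ there is a constant class $\beta\in H^2(Y_b,\Z/2)$ with
the following property. If $b\in U$, and $\beta$ is the reduction of a divisor class on $Y_b$,
then every smooth quartic {\rm(\ref{normal})} with $(f,g,h)=b$ is unirational.
\end{lem}
\begin{proof}
The vector $(x_0,\ldots,x_3,0,0)$ spans a subbundle $\cal{I}\cong\OO(-H)$ of $\cal{E}$. By
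Euler's formula its image under $A$ is $3(e^{-1}\nabla f,g_1,g_2)$. This vanishes nowhere,
and $\cal{I}$ is isotropic. Thus $A$ induces a form on the rank four bundle
$\cal{I}^\perp/\cal{I}$, with the same corank and discriminant divisor. We get a quadric
surface bundle over $S$, whose fibre at $p\notin E$ is $Q_p$.

The lines in the fibres of this bundle form a smooth $\PP^1$-fibration over $Y_b$ (see
\cite[Section 3]{HVV}), and the construction can be made in the family over $U$. Let $\beta$
be the obstruction to lifting the structure group from $\op{PGL}_2$ to $\op{SL}_2$. If
$\beta$ is the reduction of a divisor class, then by the Kummer sequence the Brauer class of
the fibration vanishes, and the fibration has a rational section. The generic quadric then
contains a line defined over $\C(Y_b)$. The conjugate of this line over $\C(S)$ belongs to
the other ruling, and the two lines meet in a point defined over $\C(S)$. Now apply Lemma
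\ref{segre} with $Z=S_0$.
\end{proof}

\section{The equation $w^2=\det A$}\label{sec4}

Here we prove two results on the family of surfaces $Y_b$. The first says that the periods
have as many parameters as the number (\ref{pg}).

\begin{thm}\label{period}
The differential of the period map $b\mapsto H^{2,0}(Y_b)$ has rank at least $70$ at every
point of $\cal{B}$.
\end{thm}
\begin{proof}
Put $\cal{T}=T_S(-\log\Delta)$. We begin by showing that the Kodaira--Spencer map
$\C^{95}\to H^1(S,\cal{T})$ of the pairs $(S,\Delta)$ has rank at least $70$. No four of the
twelve points are collinear, so $H^0(T_S)=0$, and there is an exact sequence
\begin{equation*}
0\to H^0(\OO_\Delta(\Delta))\to H^1(\cal{T})\to H^1(T_S).
\end{equation*}
The space $H^1(T_S)$ consists of the first order motions of the twelve points modulo
$\mathfrak{pgl}_3$. A variation $(\dot f_3,\dot f_4)$ fixes the points exactly when both forms
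lie in the ideal $(f_3,f_4)$, and such variations form a space of dimension five. So the image
in $H^1(T_S)$ has dimension at least $25-5-8=12$. The variations $(\dot g,\dot h)$ with
$\dot f=0$ form a space of dimension $70$, which maps to $H^0(\OO_\Delta(\Delta))$. It is
therefore enough to show that the kernel of this last map has dimension at most $12$.

Consider the exact sequence
\begin{equation}\label{coker}
0\to\cal{E}(E-2H)\stackrel{A}{\longrightarrow}\cal{E}^*\to\cal{N}\to0,
\end{equation}
where $\cal{N}$ is a line bundle on $\Delta$. The map to $\cal{N}$ is given by sections
$\xi_i\in H^0(\cal{N})$ and $\eta_j\in H^0(\cal{N}(-E))$, and $(\xi,\eta)$ spans the kernel of
$A$ at each point of $\Delta$. The variation of $\det A$ vanishes on $\Delta$ if and only if
\begin{equation*}
\eta_1\alpha_1+\eta_2\alpha_2=0,\quad\mbox{where}\quad
\alpha_j=2\sum_i\frac{\partial\dot g_j}{\partial x_i}\xi_i+e\sum_k\dot h_{jk}\eta_k\in H^0(\cal{N}(2H)).
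\end{equation*}
By Lemma \ref{open}(iii) the sections $\eta_1,\eta_2$ have no common zero. Hence
$(\alpha_1,\alpha_2)=(\gamma\eta_2,-\gamma\eta_1)$ for some $\gamma\in H^0(\OO_\Delta(2H+E))$.
The class $\Delta-2H-E=7H+3\ell$ is ample, so $\gamma$ extends to $S$ by Kodaira vanishing.
Since $(2H+E)\cdot E<0$, the extension is $ec$ for a quadratic form $c$. It follows that
\begin{equation*}
\bigl(2\nabla\dot g_1,\;e\dot h_{11},\;e(\dot h_{12}-c)\bigr)\quad\mbox{and}\quad
\bigl(2\nabla\dot g_2,\;e(\dot h_{12}+c),\;e\dot h_{22}\bigr)
\end{equation*}
are sections of $\cal{E}^*(2H)$ with image zero in $\cal{N}(2H)$. By (\ref{coker}) each comes
from $H^0(\cal{E}(E))=H^0(\OO(E)^4\oplus\OO^2)$, which has dimension six. Together they
determine $(\dot g,\dot h)$, and the bound $12$ follows.

We pass to the periods by a Koszul argument of the kind used in \cite{LWP}. The sheaf
$\cal{T}$ is the invariant summand of $\pi_*T_Y$. The derivative of the period map along
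$\theta\in H^1(\cal{T})$ sends $s\in H^0(M)$ to
\begin{equation*}
s\theta\in H^1(\cal{T}(M))\subset H^1(T_Y\otimes K_Y)=H^1(\Omega_Y^1).
\end{equation*}
Choose $s_1,s_2\in H^0(M)$ with no common component. The cokernel of
$(s_1,s_2):\cal{T}\to\cal{T}(M)^2$ is a subsheaf of
\begin{equation*}
\cal{T}(2M)\cong\Omega_S^1(\log\Delta)(2M-K_S-\Delta)=\Omega_S^1(\log\Delta)(-E).
\end{equation*}
Since $S$ is rational and $\Delta$ is irreducible with non-zero cohomology class, the residue
sequence gives $H^0(\Omega_S^1(\log\Delta))=0$. So the cokernel has no non-zero section, and
$s_1\theta=s_2\theta=0$ forces $\theta=0$.
\end{proof}

For very general $b$, the N\'eron--Severi group of $Y_b$ is stable under $\pi_1(\cal{B},b)$,
and its classes remain of type $(1,1)$ throughout the family. Its orthogonal complement $V$ in
$H^2(Y_b,\Q)$ defines a polarized variation of Hodge structure on $\cal{B}$, and $V_\C$
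contains $H^{2,0}$.

\begin{thm}\label{monodromy}
The image of $\pi_1(\cal{B},b)$ is Zariski dense in the orthogonal group $\op{O}(V)$. Moreover,
$V$ contains a class of negative square.
\end{thm}
\begin{proof}
Keep $b$ very general, and replace $h_{11}$ by $h_{11}+t$, with $t\in\cal{P}=H^0(S,2H)$. We get a
matrix $A_t$ with determinant
\begin{equation*}
\Phi_t=\Phi_0+t\Psi,
\end{equation*}
where $\Psi$ is $e$ times the cofactor in Lemma \ref{open}(ii). Let $\Delta_t$ be the curve
$\Phi_t=0$. Since $\Delta_0$ is irreducible and $\Psi$ is a non-zero section of $\Delta-2H$, the
set $Z:\;\Phi_0=\Psi=0$ is finite. The restriction of $\Phi_t$ to $E$ does not depend on $t$, so
$\Delta_t$ is never singular on $E$. Let $\Gamma$ be the monodromy group of the double covers
over the set of $t$ with $\Delta_t$ smooth. It is contained in the image of $\pi_1(\cal{B},b)$,
and is generated by loops around the components of the discriminant in $\cal{P}$. A singular
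point of $\Delta_t$ either has $\Psi\neq0$ or belongs to $Z$, and we consider these cases in turn.

Suppose first that $\Psi(x)\neq0$. The $t$ with $\Delta_t$ singular at $x$ form a translate of
$H^0(2H\otimes\mathfrak{m}_x^2)$. As $x$ varies they sweep out an irreducible set, with closure
$\cal{D}$. The space $H^0(2H\otimes\mathfrak{m}_x^2)$ contains all products of two linear forms
vanishing at $x$. It therefore maps onto $\mathfrak{m}_x^2/\mathfrak{m}_x^3$ and has no base
point other than $x$. So a general such $\Delta_t$ has a node at $x$, and by Bertini's theorem it
is smooth outside $Z\cup\{x\}$. It is also smooth at each $z\in Z$, because
\begin{equation}\label{base}
d\Phi_t(z)=d\Phi_0(z)+t(z)\,d\Psi(z)
\end{equation}
vanishes for at most one value of $t(z)$. The critical value of $\Phi_t$ near $x$ has non-zero
differential $\tau\mapsto\tau(x)\Psi(x)$. Hence $\cal{D}$ is a hypersurface, and by the
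Picard--Lefschetz formula a loop around it acts as the reflection in a class $\delta$ with
$\delta^2=-2$.

Suppose next that some $\Delta_t$ is singular at $z\in Z$. Then $z\notin E$ and $d\Psi(z)\neq0$,
and by (\ref{base}) these $t$ form an affine hyperplane. Adding to $t$ a form $\tau$ vanishing at
$z$ changes the quadratic part of $\Phi_t$ at $z$ by $d\tau\,d\Psi$, with $d\tau$ arbitrary. So a
general member of the hyperplane has a node at $z$ and, by the argument above, no other singular
point. We claim that a loop around this hyperplane acts trivially.

For such $t$ the matrix $A_t(z)$ has corank at most two, as $z$ is a node. If the corank were one,
then $\Psi(z)=0$ would give $\eta_1=0$ for the kernel vector $v$. Then $v$ would also span the
kernel of $A_0(z)$, and $v^t\,dA_t\,v=v^t\,dA_0\,v\neq0$ would make $\Delta_t$ smooth at $z$. So
the corank is two. Take a disc transversal to the hyperplane, with parameter $s$, and split off an
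invertible $4\times4$ block. Up to a unit, the determinant near $z$ becomes that of a symmetric
$2\times2$ matrix vanishing at the origin. It can thus be written as $a_1^2+a_2^2+r^2$, with
$a_1,a_2,r$ vanishing at the origin. Since $z$ is a node, after a constant orthogonal substitution
we may assume that $a_1,a_2,s$ are local coordinates, and that the derivatives
$r_i=\partial r/\partial a_i$ vanish at the origin. For fixed $s$ the critical point satisfies
$a_i=-rr_i$, so the critical value is
\begin{equation*}
r^2(1+r_1^2+r_2^2).
\end{equation*}
This vanishes to even order in $s$. The loop acts as an even power of a reflection, which proves
the claim.

Because $\cal{D}$ is irreducible, $\Gamma$ is generated by the reflections in the classes of the
orbit $\Gamma\delta$. Let $V'$ be the rational span of this orbit. Then $V'^\perp$ is the space of
$\Gamma$-invariant classes. By the global invariant cycle theorem \cite[4.1.1]{Del1}, it is the
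image of the second cohomology of a smooth compactification of the total space
$w^2=\Phi_0+t\Psi$. This total space is rational, as one sees by solving for one coefficient of
$t$. Hence $V'^\perp$ consists of rational divisor classes. It contains the ample class $\pi^*L$,
so by the Hodge index theorem the intersection form is non-degenerate on $V'^\perp$, and thus on
$V'$.

A non-zero $\Gamma$-stable subspace of $V'_\C$ pairs non-trivially with some class of the orbit.
It then contains that class, and hence all of them. So $V'_\C$ is irreducible. As it contains
$H^{2,0}\neq0$, it meets the N\'eron--Severi group trivially, and therefore $V'=V$.

A lemma of Deligne \cite[4.4.2]{Del2} asserts that if a non-degenerate complex quadratic space is
spanned by one orbit of vectors of square $-2$ under the group generated by the reflections in
these vectors, then this group is finite or Zariski dense in the orthogonal group. If $\Gamma$ were
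finite, the intersection form on $V_\R$ would be definite, by Schur's lemma. But it is negative on
$\delta$ and positive on the real part of a non-zero holomorphic $2$-form. So $\Gamma$ is Zariski
dense in $\op{O}(V)$.
\end{proof}

\section{The equation $F=0$ for a dense set of quartics $F$}\label{sec5}

We can now prove our main result.

\begin{thm}\label{main}
The set of smooth unirational quartic hypersurfaces in $\PP^5$ is dense in $\PP^{125}(\C)$ in the
Euclidean topology.
\end{thm}
\begin{proof}
We shall show that every small ball $U\subset\cal{B}$ contains a point at which the class $\beta$
of Lemma \ref{brauer} is the reduction of a divisor class. By Lemma \ref{general}, the smooth
quartics form a dense open subset of $\cal{W}$, and $\op{GL}_6\cdot\cal{W}$ is dense in $\C^{126}$.
The theorem will therefore follow from Lemma \ref{brauer}.

We use the Ax--Schanuel theorem of Bakker and Tsimerman \cite[Theorem 1.1]{BT}, in the following
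local form. Take a polarized integral variation of Hodge structure on a smooth variety $\cal{B}$.
Let $\mathbf{G}$ be its algebraic monodromy group, that is, the identity component of the Zariski
closure of the monodromy. Let $\check D$ be the orbit of the Hodge filtration under
$\mathbf{G}(\C)$, and $\varphi:U\to\check D$ the period map on a ball. If $W\subset\check D$ is an
irreducible algebraic subvariety, then any component of $\varphi^{-1}(W)$ of codimension less than
$\op{codim}W$ lies in a proper weakly special subvariety of $\cal{B}$. Here an irreducible
subvariety is weakly special if it is maximal among those with its algebraic monodromy group. By a
theorem of Andr\'e, this group is normal in the generic Mumford--Tate group of the subvariety; see
\cite[Section 2]{KU}.

We apply this to $V$. By (\ref{pg}) and Theorem \ref{monodromy}, we have $\dim V>140$, the group
$\mathbf{G}=\op{SO}(V)$ is almost simple, and $\check D$ is the variety of isotropic subspaces of
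dimension $70$ in $V_\C$. Choose $b\in U$ very general, so that its Mumford--Tate group is the
generic one. The algebraic monodromy group of a proper weakly special subvariety through $b$ is a
proper connected normal subgroup of $\mathbf{G}$, and so is trivial. The period map is then locally
constant on this subvariety.

Choose a non-zero $\lambda\in V_\R$ of type $(1,1)$ at $b$; it satisfies $\lambda^2<0$. The
isotropic $k$-planes in a non-degenerate quadratic space of dimension $N\geq2k$ form a variety of
pure dimension $k(N-k)-k(k+1)/2$. Hence the subspaces orthogonal to $\lambda$ form a subvariety
$W\subset\check D$ of pure codimension $70$. A component of $\varphi^{-1}(W)$ through $b$ of
codimension less than $70$ would lie in a fibre of $\varphi$, by what has just been said. This is
impossible by Theorem \ref{period}. Thus $\varphi^{-1}(W)$ has codimension $70$ at $b$.

Let $\omega_1,\ldots,\omega_{70}$ be a holomorphic frame of $H^{2,0}$ over $U$, and for
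$\mu\in V_\R$ put
\begin{equation*}
\psi_\mu=(\mu\cdot\omega_1,\ldots,\mu\cdot\omega_{70}):\;U\to\C^{70}.
\end{equation*}
The zeros of $\psi_\mu$ are the points at which $\mu$ has type $(1,1)$. On a general linear slice
of dimension $70$ through $b$, the map $\psi_\lambda$ has an isolated zero at $b$. Its local degree
is positive, so $\psi_\mu$ has a zero for every $\mu$ close to $\lambda$. We obtain a non-empty
open cone $\Omega\subset V_\R$, each element of which has type $(1,1)$ at some point of $U$.

Since $Y_b$ is simply connected, $\beta$ lifts to a class $\beta_0\in H^2(Y_b,\Z)$. Write
$\beta_0=\beta'+\beta''$, with $\beta'\in V$ and $\beta''\in V^\perp$. An open cone meets every
translate of a lattice, so $\beta'+2\nu\in\Omega$ for some $\nu\in V\cap H^2(Y_b,\Z)$. The class
$\beta''$ has type $(1,1)$ everywhere on $U$. Hence $\beta_0+2\nu$ has type $(1,1)$ at some point
of $U$. There it is a divisor class, by the Lefschetz theorem, and its reduction is $\beta$.
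\end{proof}

\begin{cor}
The smooth unirational quartic fourfolds with algebraic coefficients are dense in $\PP^{125}(\C)$
in the Euclidean topology.
\end{cor}
\begin{proof}
For each $d$, the smooth quartics dominated by a map from $\PP^4$ given by forms of degree $d$ make
up a constructible set defined over $\Q$. The algebraic points of such a set are dense in its
complex points.
\end{proof}

\begin{rem}
{\rm The argument does not reach the general quartic. The linear changes of variables preserving the
point $o$ and the space $y_1=y_2=0$ form a group of dimension $25$. So $b$ has $95-25=70$ moduli,
and all of them are used to satisfy the $70$ equations $\psi_\mu=0$. Only the $21$ coefficients of
$F'$ remain free.}
\end{rem}

\section{The equation $u^3l+z_1c_1+z_2c_2+z_3c_3=0$}\label{sec6}

In this last section the coordinates are $x_0,x_1,u,z_1,z_2,z_3$, and we consider quartics
\begin{equation}\label{triple}
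X:\;F=u^3l+z_1c_1+z_2c_2+z_3c_3=0,
\end{equation}
with $l$ linear and $c_1,c_2,c_3$ cubic. The plane $\Pi:\;z_1=z_2=z_3=0$ cuts out
$3\Lambda+\Lambda'$, where $\Lambda$ is the line $u=0$ and $\Lambda'$ is the line $l=0$. We shall
place the tangent process on the plane cubics residual to $\Lambda'$ in a one-parameter family of
self-maps of $X$. Harris and Tschinkel \cite{HT} used such residual cubics to construct rational
points on quartics.

\begin{thm}\label{divisor}
The closure of the set of quartics projectively equivalent to one of the form {\rm(\ref{triple})}
is an irreducible hypersurface in $\PP^{125}$. Its general member is smooth and unirational.
\end{thm}
\begin{proof}
The forms (\ref{triple}) make up a subspace of codimension $12$, and the flags $\Lambda\subset\Pi$
depend on $11$ parameters. So the closure is irreducible of codimension at least one. Take
\begin{equation*}
F=u^3x_0+z_1x_0^3+z_2x_1^3+z_3ux_1(x_0+x_1).
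\end{equation*}
Multiply $\partial F/\partial z_1,\partial F/\partial z_2,\partial F/\partial z_3$ by $x_0,x_1,u$,
and $\partial F/\partial u$ by $x_0,x_1$. The eleven products are linearly independent modulo
$(u^3,z_1,z_2,z_3)$, and so the codimension is exactly one.

This example is smooth along the base locus $\Lambda$ of the system (\ref{triple}), so a general
member $X$ is smooth. Adding $x_1^2x_0z_1$ to the example gives the quadric $uz_3+x_0z_1=0$ at
$(0:1:0:\cdots:0)$. Hence $Q_q$ is smooth for general $X$ and general $q\in\Lambda$. Also $X$ has no
flat point, since smooth quartics with a flat point have codimension at least $11-5=6$.

We first construct the self-maps. For general $p\in X$, the tangent hyperplane $T_pX$ meets
$\Lambda$ in one point $q$. This point moves with $p$, because $\partial F/\partial x_0$ and
$\partial F/\partial x_1$ are linearly independent, and so $Q_q$ is smooth. The lines of $\Pi$
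through $q$ form a line on $Q_q$, and exactly one of them, $m_0=\Pi\cap T_pX$, lies in $T_pX$. Thus
the lines $m\in Q_q$ contained in $T_pX$ form a plane section of $Q_q$ which is smooth at $m_0$. Its
component through $m_0$ is isomorphic to $\PP^1$ over $\C(X)$. For $m$ on this component, the line
joining $p$ and $\rho(q,m)$ is tangent to $X$ at $p$. Let $\phi(p,m)$ be its fourth point of
intersection with $X$. This defines a rational map
\begin{equation*}
\phi:\;X\times\PP^1\dashrightarrow X.
\end{equation*}

Indeed, $r_0=\rho(q,m_0)$ is the point $\Lambda'\cap T_pX$, and is distinct from $q$. The plane
spanned by $p$ and $\Lambda'$ meets $X$ in $\Lambda'$ and a cubic through $p$. This cubic is smooth,
by generic smoothness applied to the blow-up of $X$ along $\Lambda'$, and the line $pr_0$ is its
tangent at $p$. So $\phi$ is defined at $(p,m_0)$, where it gives the tangent process on the cubic.
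In particular $\phi$ is dominant. Further, $\phi(p,m)$ depends on $m$. Otherwise all the points
$\rho(q,m)$ would lie on the line $pr_0$, which meets $X$ in a finite set. They would then equal
$r_0$, forcing $m=m_0$.

Next we show that every finite set $\Sigma\subset X$ is disjoint from some unirational divisor. For
$r\in X$ let $N_r\subset X$ be the locus $\partial_rF=\partial_r^2F=0$. In coordinates
(\ref{taylor}) centred at $r$, the quadric $P=\partial_r^2F=6x_0F_1+2F_2$ is irreducible, since $r$
is not flat. The coordinate ring of $X$ is factorial, by the Lefschetz theorem, and agrees with the
polynomial ring in degrees below four. If $N_r$ contained a divisor, we would therefore have
$\partial_rF=Pk$ with $k\neq0$ linear. Differentiating gives $P(1-\partial_rk)=6F_1k$, contrary to
irreducibility. So $N_r$ has codimension two.

Choose a general free line $R\subset X$. It misses $N_r$ for all $r\in\Sigma$. By Tsen's theorem the
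quadrics $Q_a$, for general $a\in R$, form a rational threefold. Let $D$ be the closure of its image
under $\rho$. Every $r\in D$ satisfies the closed condition $N_r\cap R\neq\emptyset$, so $D$ misses
$\Sigma$. Only finitely many lines of $X$ pass through a general $a\in R$. Hence $F_3$ does not
vanish identically on $Q_a$, and by (\ref{rho}) the image of $Q_a$ is a surface in $T_aX$. Since the
normal bundle of $R$ is trivial, the hyperplanes $T_aX$ have only $R$ in common. These surfaces
therefore move with $a$, and $D$ is a unirational divisor.

Finally, choose a dense open set $O\subset X\times\PP^1$ on which $\phi$ is a smooth morphism with
non-zero derivative along $\PP^1$. A component of a fibre of $\phi|_O$ projects onto an open subset
of an irreducible projective curve $C\subset X$. Let $\Sigma\subset C$ be a non-empty finite set
containing the complement of this subset, and take $D$ as above. As $\op{Pic}X=\Z$, the divisor $D$
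is ample. So it meets $C$ in a non-empty finite set, disjoint from $\Sigma$. The restriction of
$\phi$ to the unirational fourfold $O\cap(D\times\PP^1)$ then has a fibre with an isolated point. It
is therefore dominant, and $X$ is unirational.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} B. Bakker, J. Tsimerman, {\it The Ax--Schanuel conjecture for variations of Hodge
structures}, Invent. Math. 217 (2019), 77--94.

\bibitem{CM} A. Conte, J. P. Murre, {\it On a theorem of Morin on the unirationality of the quartic
fivefold}, Atti Accad. Sci. Torino Cl. Sci. Fis. Mat. Natur. 132 (1998), 49--59.

\bibitem{Cor} M. Cornalba, {\it Una osservazione sulla topologia dei rivestimenti ciclici di variet\`a
algebriche}, Boll. Un. Mat. Ital. A (5) 18 (1981), 323--328.

\bibitem{Del1} P. Deligne, {\it Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{Del2} P. Deligne, {\it La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980), 137--252.

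\bibitem{ES} S. Eterovi\'c, T. Scanlon, {\it Likely intersections}, arXiv:2211.10592.

\bibitem{HT} J. Harris, Yu. Tschinkel, {\it Rational points on quartics}, Duke Math. J. 104 (2000),
477--500.

\bibitem{HPT} B. Hassett, A. Pirutka, Yu. Tschinkel, {\it Stable rationality of quadric surface bundles
over surfaces}, Acta Math. 220 (2018), 341--365.

\bibitem{HVV} B. Hassett, A. V\'arilly-Alvarado, P. Varilly, {\it Transcendental obstructions to weak
approximation on general K3 surfaces}, Adv. Math. 228 (2011), 1377--1404.

\bibitem{KU} N. Khelifa, D. Urbanik, {\it Existence and density of typical Hodge loci},
arXiv:2303.16179.

\bibitem{Kol} J. Koll\'ar, {\it Rational Curves on Algebraic Varieties}, Springer, Berlin, 1996.

\bibitem{LWP} D. Lieberman, R. Wilsker, C. Peters, {\it A theorem of local-Torelli type}, Math. Ann. 231
(1977), 39--45.

\bibitem{Mas} A. Massarenti, {\it Quartic and quintic hypersurfaces with dense rational points}, Forum
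Math. Sigma 11 (2023), e55.

\bibitem{Mor} U. Morin, {\it Sull'unirazionalit\`a dell'ipersuperficie del quarto ordine dell'$S_6$},
Rend. Sem. Mat. Univ. Padova 21 (1952), 406--409.

\bibitem{Pau} M. Paulsen, {\it On the rationality of quadric surface bundles}, arXiv:1811.05271.

\bibitem{Seg} B. Segre, {\it Variazione continua ed omotopia in geometria algebrica}, Ann. Mat. Pura Appl.
(4) 50 (1960), 149--186.

\bibitem{Voi} C. Voisin, {\it (Stable) rationality is not deformation invariant}, arXiv:1511.03591,
Proposition 2.4.

\end{thebibliography}

\end{document}
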